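\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ii}{\mathfrak i}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fu}{\mathfrak u}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{^{\langle1\rangle}}
\newcommand{\cyc}{\sum_{\mathrm{cycl}}}
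\newcommand{\sD}{\mathsf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Berger's holonomy theorem for generalised Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Abstract}
All generalised Levi-Civita connections of a generalised Riemannian metric on an exact Courant algebroid have the same mixed-type components. These are two metric connections with closed skew-symmetric torsion $\pm H$. We classify their irreducible holonomy groups. On compact manifolds, exactly the Riemannian holonomy groups occur. On complete manifolds there is exactly one further series, $\Sp(m)\U(1)$. Without completeness every connected subgroup of $\SO(n)$ occurs, and we determine all geometries whose holonomy is irreducible and outside the list for complete manifolds. They are locally non-abelian T-duals of Euclidean space or gauged Wess--Zumino--Witten models of isotropy irreducible spaces. No symmetry, field equation or parallelism of the torsion is assumed.

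\medskip\noindent
\textit{MSC classification:} 53D18, 53C29, 53C30.

\noindent
\textit{Key words:} generalised metrics, holonomy, closed torsion, generalised prolongation.

\section{Introduction}

This article concerns generalised Riemannian metrics $\mathcal G$ on exact Courant algebroids over a connected manifold $M$ of dimension $n\ge2$. Such a structure amounts to a Riemannian metric $g$ and a closed three-form $H$. Its generalised Levi-Civita connections are not unique. Cort\'es, Mackevicius, Mohaupt and Schiller \cite{CMMS} single out a canonical one for each divergence operator and compute its curvature. The ambiguity affects only the pure-type components. The mixed-type components of every generalised Levi-Civita connection are the Bismut connections
\[
\nabla^\pm=\nabla^g\pm\tfrac12g^{-1}H .
\]
Their holonomy groups are therefore invariants of $\mathcal G$ alone, and they constrain the structures that any generalised Levi-Civita connection can preserve. We call the restricted holonomy group of $\nabla^+$ the \emph{Bismut holonomy} of $(M,g,H)$. The results for $\nabla^-$ follow by changing the sign of $H$.

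For $H=0$, Berger's theorem \cite{Berger,Besse} says that an irreducible restricted holonomy group is either that of a symmetric space or one of
\begin{equation}\label{list}
\SO(n),\quad \U(m),\quad \SU(m),\quad \Sp(m)\Sp(1),\quad \Sp(m),\quad \mathrm G_2,\quad \mathrm{Spin}(7).
\end{equation}
We refer to the groups of both kinds as \emph{Riemannian holonomy groups}. Our first result is the corresponding classification for arbitrary closed $H$.

\begin{theorem}\label{A}
Let $G\subset\SO(n)$ be a connected Lie subgroup acting irreducibly on $\mathbb R^n$.
\begin{enumerate}
\item $G$ is the Bismut holonomy of a compact $(M,g,H)$ if and only if it is a Riemannian holonomy group.
\item $G$ is the Bismut holonomy of some $(M,g,H)$ with $g$ complete if and only if it is a Riemannian holonomy group or $\Sp(m)\U(1)\subset\SO(4m)$, $m\ge2$.
\item If completeness is not required, then $G$ is always a Bismut holonomy. This also holds for reducible $G$.
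\end{enumerate}
\end{theorem}

The additional groups in part 3 arise in a very restricted way. Let $\sD$ be a Lie group with Lie algebra $\fd$ and a bi-invariant metric of signature $(n+k,k)$. Let $\g,\fl\subset\fd$ be isotropic subalgebras of dimension $k$. The metric and the Cartan three-form of $\sD$ induce a generalised Riemannian metric on the regular part of the local biquotient $L\backslash\sD/G$. We denote this space by $M(\fd,\g,\fl)$; see Section~\ref{models}.

\begin{theorem}\label{B}
Suppose that the Bismut holonomy $G$ of $(M,g,H)$ acts irreducibly on $V=\mathbb R^n$, and let $\g$ be its Lie algebra. Then one of the following holds.
\begin{enumerate}
\item[(a)] $G$ is one of the groups \eqref{list} or $\Sp(m)\U(1)$.
\item[(b)] $G$ is the holonomy group of a symmetric space. The pair $(g,H)$ is real analytic, and its germ at a point is determined up to isomorphism by a jet whose order depends only on $G$.
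\item[(c)] $(M,g,H)$ is locally isomorphic to $M(\fd,\g,\g)$, where $\fd=\g\oplus V\oplus\g^*$ is the double extension \eqref{double}.
\item[(d)] $V\cong\fk/\g$ for a non-symmetric isotropy irreducible pair with $\fk$ compact and simple, and $(M,g,H)$ is locally isomorphic to $M(\fk\oplus\bar\g,\g,\fl)$. Here $\bar\g$ is $\g$ with the opposite scalar product, $\g$ is embedded diagonally, and $\fl$ is the graph of an isometric homomorphism $\iota:\g\to\fk$.
\end{enumerate}
\end{theorem}

The classification theorems for skew-symmetric torsion known to us make additional assumptions. Cartan and Schouten \cite{CaS} treat flat connections. Cleyton and Swann \cite{ClS} and Cleyton, Moroianu and Semmelmann \cite{CMS} assume that the torsion is parallel. The skew-torsion holonomy theorem of Olmos and Reggiani \cite{OR} and Nagy \cite{Nagy}, and its application by Reggiani \cite{Reg}, concern the algebra generated by the endomorphisms $H(X,\cdot)$, which can be all of $\so(n)$ even if the holonomy is small. Here the only assumption on the torsion is $dH=0$.

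The proofs start from the first generalised prolongation $\g\pr$ \cite{CD}, which measures the non-uniqueness of torsion-free generalised connections in \cite{CMMS}. For $\g\subset\so(n)$ it is the same space as the space of weak curvature tensors in Lorentzian holonomy theory. Leistner's theorem \cite{Leistner} therefore shows that it vanishes for every irreducible group not listed in Theorem~\ref{A}(2). The main new step is Theorem~\ref{structure}: if $\g\pr=0$, then a quadratic Lie algebra of dimension $n+2\dim\g$ acts transitively on the holonomy bundle. Its proof enlarges the generalised tangent bundle by $\g\oplus\g^*$. This device, and the auxiliary $\Lambda^2\g$-valued field that comes with it, are due to Pol\'a\v cek and Siegel \cite{PS}; see also \cite{Butter,HHO}. The model spaces are known in physics, as explained in Section~\ref{physics}. What we prove is that no other geometries occur.

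Section~\ref{prolongation} determines when $\g\pr$ vanishes. Section~\ref{models} constructs the models and proves Theorem~\ref{A}(3). Section~\ref{vanishing} contains the structure theorem, and Section~\ref{local} deduces Theorem~\ref{B}. Sections~\ref{complete} and~\ref{compact} treat complete and compact manifolds. The classification results taken from the literature are stated where they are used.

\section{The first generalised prolongation}\label{prolongation}

We use the conventions of \cite{CMMS}. On $\mathbb TM=TM\oplus T^*M$, with anchor $\pi$, we have
\begin{align*}
\la X+\alpha,Y+\beta\ra&=\tfrac12\big(\alpha(Y)+\beta(X)\big),\\
[X+\alpha,Y+\beta]&=[X,Y]+\mathcal L_X\beta-\iota_Yd\alpha+H(X,Y,\cdot).
\end{align*}
The eigenbundles $E_\pm$ of $\mathcal G$ consist of the vectors $X_\pm=X\pm gX$. We write $\nabla=\nabla^+$ and denote its curvature by $R$. Its torsion is $H$, and by Hitchin's formula \cite{Hitchin}
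\begin{equation}\label{hitchin}
[X_-,Y_+]_+=(\nabla_XY)_+ .
\end{equation}

Let $V=\mathbb R^n$, with scalar product $(\cdot,\cdot)$ and orthonormal basis $(u_i)$, and let $\g\subset\so(V)$ be a subalgebra. For $A\in V^*\otimes\g$ put
\[
(\partial A)(u,v,w)=\cyc(A_uv,w),\qquad (\tr A)(v)=\sum_i(A_{u_i}v,u_i).
\]
The \emph{first generalised prolongation} is $\g\pr=\ker\partial\subset V^*\otimes\g$. In the Lorentzian literature it is often denoted $\mathcal P(\g)$. We use the following results.

\begin{theorem}\label{LG}
\begin{enumerate}
\item {\rm(Leistner \cite{Leistner})} If a subalgebra $\fh\subset\so(V)$ is spanned by the values of the elements of $\fh\pr$, then it is the holonomy algebra of a Riemannian manifold.
\item {\rm(Galaev \cite{Galaev})} Let $\g\oplus V$ be the Lie algebra of an irreducible symmetric space whose holonomy group is not in \eqref{list}. Then $\g\pr$ consists of the maps $u\mapsto[u,v]$, $v\in V$.
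\end{enumerate}
\end{theorem}

\begin{proposition}\label{dichotomy}
If $\g\subset\so(V)$ is irreducible and $\g\pr\ne0$, then $\g$ is a Riemannian holonomy algebra or $\fsp(m)\oplus\fu(1)$.
\end{proposition}

\begin{proof}
The values of the elements of $\g\pr$ span a non-zero ideal $\fh\subset\g$ with $\fh\pr=\g\pr$. It is a Riemannian holonomy algebra by Theorem~\ref{LG}. The summands of its de Rham decomposition are its isotypic components, so $\g$ preserves them. Hence $\fh$ is irreducible.

Suppose that $\fh\neq\g$. The orthogonal complement of $\fh$ in $\g$ for the trace form commutes with $\fh$, so it contains a complex structure by Schur's lemma. Thus $\fh\subset\su(n/2)$. A metric with holonomy algebra $\fh$ is then Ricci-flat and non-flat, hence not locally symmetric. By Berger's theorem, either $\fh=\su(m)$ with $m\ge3$, or $\fh=\fsp(m)$. The centralisers in $\so(V)$ are $\fu(1)$ and $\fsp(1)$ respectively. So $\g$ is $\fu(m)$, $\fsp(m)\oplus\fsp(1)$ or $\fsp(m)\oplus\fu(1)$.
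\end{proof}

We recall that a connected irreducible subgroup of $\SO(V)$ is compact and that the centre $\mathfrak z$ of its Lie algebra has dimension at most one. If $n\ge3$, then $\g'=[\g,\g]$ is non-zero and annihilates no non-zero vector of $V$.

\section{Biquotients of quadratic Lie groups}\label{models}

Let $\fd$ be a Lie algebra with an invariant scalar product of signature $(n+k,k)$, and let $\sD$ be the corresponding simply connected group. Let $\g,\fl\subset\fd$ be isotropic subalgebras of dimension $k$. We let $\g$ act on $\sD$ by right translations and $\fl$ by left translations. Trivialise $T\sD$ by the left-invariant Maurer--Cartan form $\phi$, and put $\fl_\gamma=\Ad_{\gamma^{-1}}\fl$. The \emph{regular set} is
\[
\sD_0=\{\gamma\in\sD:\ \text{the pairing of $\g$ with $\fl_\gamma$ is nondegenerate}\}.
\]
For $\gamma\in\sD_0$ we have
\[
\fd=\g\oplus\fm_\gamma\oplus\fl_\gamma,\qquad \fm_\gamma=(\g\oplus\fl_\gamma)^\perp ,
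\]
and $\fm_\gamma$ is positive definite of dimension $n$. Write $\phi=\phi_\g+\phi_\fm+\phi_\fl$ accordingly. This splitting of $T\sD_0$ is invariant under both actions.

Let $M(\fd,\g,\fl)$ denote any local orbit space of $\sD_0$. Its tangent spaces are identified with the $\fm_\gamma$, and we define
\[
g(x,y)=\la x,y\ra,\qquad H(x,y,z)=-\la[x,y],z\ra,\qquad x,y,z\in\fm_\gamma .
\]
The projection $\fm_\gamma\to V:=\g^\perp/\g$ is an isometry. The local quotient of $\sD_0$ by $\fl$ is a local principal $\g$-bundle over $M(\fd,\g,\fl)$. It carries the soldering form and connection form
\begin{equation}\label{modelforms}
\theta=\phi_\fm \bmod\g,\qquad \omega=\phi_\g ,
\end{equation}
which define a metric connection on the tangent bundle.

\begin{proposition}\label{modelprop}
The form $H$ is closed, and the connection defined by \eqref{modelforms} is $\nabla^+$. Its curvature is $R(x,y)=[x,y]_\g$, acting on $V$.
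\end{proposition}

\begin{proof}
Let $X,Y$ be vector fields tangent to $\fm$, with values $x,y$ at $\gamma$. The form $\phi-\phi_\fl$ takes values in $\g^\perp$ and represents $\theta$. We have
\[
d(\phi-\phi_\fl)(X,Y)=-[x,y]+\phi_\fl([X,Y]).
\]
Pairing with $z\in\fm_\gamma$ shows that the torsion is $H$.

Consider the closed bi-invariant three-form $\eta(a,b,c)=-\la[a,b],c\ra$ and the two-form $B(a,b)=\la a_\g,b_\fl\ra-\la b_\g,a_\fl\ra$, which is invariant under both actions. Let $\phi^R$ be the right-invariant Maurer--Cartan form. For the generators of $\xi\in\g$ and $l\in\fl$ we find
\[
\iota_\xi\eta=d\la\xi,\phi\ra,\quad \iota_\xi B=\la\xi,\phi\ra,\quad
\iota_l\eta=-d\la l,\phi^R\ra,\quad \iota_lB=-\la l,\phi^R\ra .
\]
By Cartan's formula, $\eta+dB$ is basic. The form $dB$ vanishes on $\Lambda^3\fm$, because $B$ is a sum of products of two one-forms annihilating $\fm$. So $\eta+dB$ is the pull-back of $H$, and $dH=0$.

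Finally, $\la\phi_\g,\Ad_{\gamma^{-1}}l\ra=\la\phi^R,l\ra$. Differentiating and evaluating on $X,Y$ gives $\la d\omega(X,Y),\Ad_{\gamma^{-1}}l\ra=\la[x,y],\Ad_{\gamma^{-1}}l\ra$ for all $l\in\fl$. This is the curvature formula.
\end{proof}

For any subalgebra $\g\subset\so(V)$, the \emph{double extension} \cite{MR} is the space $\fd=\g\oplus V\oplus\g^*$ with the scalar product
\begin{equation}\label{product}
\la\xi+v+\alpha,\xi'+v'+\alpha'\ra=\alpha(\xi')+\alpha'(\xi)+(v,v')
\end{equation}
and the brackets
\begin{equation}\label{double}
[\xi,a]=\xi\cdot a,\qquad [v,w]=\big(\xi\mapsto(\xi v,w)\big)\in\g^*,\qquad [\g^*,V\oplus\g^*]=0 .
\end{equation}
Here $\xi\cdot a$ is the natural action of $\g$ on $\fd$.

\begin{proof}[Proof of Theorem~\ref{A}(3)]
Take the double extension and $\fl=\g$. For $\gamma=\exp(v+\mu)$ with $v\in V$ and $\mu\in\g^*$,
\[
\la\Ad_\gamma\xi,\xi'\ra=\mu([\xi,\xi'])-\tfrac12(\xi v,\xi'v).
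\]
Suppose that this vanishes for all $\xi'$. Taking $\xi'=\xi$ gives $\xi v=0$, and then $\xi\cdot\mu=0$. Choose $\mu$ regular, so that its stabiliser $\mathfrak t$ is abelian. Choose $v$ with a non-zero component in every real weight space of $\mathfrak t$. Then $\xi=0$, so $\gamma\in\sD_0$.

Near $\gamma$, the holonomy algebra of $M(\fd,\g,\g)$ is contained in $\g$. An element of $\fl_\gamma$ orthogonal to all $R(x,y)$ acts trivially on $\fl_\gamma^\perp/\fl_\gamma$, by Proposition~\ref{modelprop}. This action is faithful because $\fl_\gamma$ is conjugate to $\g$. Hence the curvature spans $\g$.
\end{proof}

\section{The holonomy bundle in the case of vanishing prolongation}\label{vanishing}

In this section we replace $M$ by its universal cover. Let $G\subset\SO(V)$ be the holonomy group of $\nabla$, not necessarily irreducible, and let $k=\dim\g$. Let $P\to M$ be the holonomy bundle, with soldering form $\theta$ and connection form $\omega$. Any two points of $P$ are joined by a horizontal curve.

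We regard tensors on $M$ as equivariant functions on $P$. Let $B_v$ be the standard horizontal fields and $\xi^\#$ the fundamental fields, so that
\[
[\xi^\#,B_v]=B_{\xi v},\qquad [B_u,B_v]=-B_{H(u,v)}-R(u,v)^\# .
\]

Equip $\mathbb TP$ with the bracket twisted by the pull-back of $H$. For $\xi\in\g$, $v\in V$ and $\alpha\in\g^*$ define sections
\[
e_\xi=\xi^\#,\qquad e_v=B_v+(\theta,v),\qquad e_\alpha=2\,\alpha\circ\omega,\qquad \bar e_v=B_v-(\theta,v).
\]
Let $\fd=\g\oplus V\oplus\g^*$, for now only as a $G$-module with the scalar product \eqref{product}. The $\bar e_v$ span a negative definite subbundle $F_-\subset\mathbb TP$. The map $a\mapsto e_a$ is an isometric trivialisation of $F_+=F_-^\perp$ by $\fd$.

By a \emph{frame} we mean a $G$-equivariant isometric trivialisation $a\mapsto s_a$ of $F_+$ with $s_\xi=e_\xi$ for $\xi\in\g$. The bracket with $e_\xi$ is the Lie derivative along $\xi^\#$, so
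\begin{equation}\label{equiv}
[e_\xi,s_a]=s_{\xi\cdot a},\qquad [e_\xi,\bar e_x]=\bar e_{\xi x}.
\end{equation}
To a frame we attach the functions
\[
\Gamma_x(a,b)=\la[\bar e_x,s_a],s_b\ra,\qquad C(a,b,c)=\la[s_a,s_b],s_c\ra .
\]
On sections with constant scalar products, $\la[\cdot,\cdot],\cdot\ra$ is totally skew-symmetric. Consequently $[s_a,s_b]$ lies in $F_+$ if and only if $\Gamma_x(a,b)=0$ for all $x\in V$. By \eqref{equiv},
\begin{equation}\label{known}
\Gamma_x(\xi,\cdot)=0,\qquad C(\xi,v,w)=(\xi v,w).
\end{equation}

\begin{lemma}
For every frame,
\begin{equation}\label{jacobi}
B_x\,C(a,b,c)=\sum_{\mathrm{cycl}(a,b,c)}\Big(\pi(s_a)\,\Gamma_x(b,c)+\big\la[\bar e_x,s_a],[s_b,s_c]\big\ra\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $dH=0$, we have the Jacobi identity
\[
[\bar e_x,[s_a,s_b]]=[[\bar e_x,s_a],s_b]+[s_a,[\bar e_x,s_b]].
\]
Pair it with $s_c$. Use the invariance of the scalar product and the rule $\la[s,s']+[s',s],s''\ra=\pi(s'')\la s,s'\ra$. The three terms become
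\begin{gather*}
B_xC(a,b,c)-\la[s_a,s_b],[\bar e_x,s_c]\ra,\\
\pi(s_c)\Gamma_x(a,b)-\pi(s_b)\Gamma_x(a,c)+\la[\bar e_x,s_a],[s_b,s_c]\ra,\\
\pi(s_a)\Gamma_x(b,c)-\la[\bar e_x,s_b],[s_a,s_c]\ra .
\end{gather*}
Rearranging gives \eqref{jacobi}.
\end{proof}

Applied to the frame $e$, this yields a known form of the first Bianchi identity.

\begin{lemma}\label{bianchi}
We have $[\bar e_x,e_v]_+=-e_{R(x,v)}$ and $\nabla_xH=\partial\big(R(x,\cdot)\big)$.
\end{lemma}

\begin{proof}
By definition,
\[
[\bar e_x,e_v]=[B_x,B_v]+\iota_{B_x}d(\theta,v)+\iota_{B_v}d(\theta,x)+H(x,v,\cdot).
\]
The scalar products of the four terms with $e_w$ are $-\frac12,-\frac12,\frac12,\frac12$ times $H(x,v,w)$. So $\Gamma_x(v,w)=0$. The scalar product with $e_\alpha$ is $-\alpha(R(x,v))$. Together with \eqref{known}, this proves the first formula.

For $[e_u,e_v]$ the third term changes sign, so $C(u,v,w)=-H(u,v,w)$. Now \eqref{jacobi} and \eqref{known} give $-B_xH(u,v,w)=-\cyc(R(x,u)v,w)$.
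\end{proof}

There is a unique decomposition
\begin{equation}\label{decomp}
H=H_0+\partial A,\qquad H_0\perp\partial(V^*\otimes\g),\qquad A\in V^*\otimes\g,\quad A\perp\g\pr .
\end{equation}
Lemma~\ref{bianchi} says that
\begin{equation}\label{nablaA}
\nabla H_0=0,\qquad \nabla_xA-R(x,\cdot)\in\g\pr .
\end{equation}

\begin{theorem}\label{structure}
Suppose that $\g\pr=0$. Then $\fd=\g\oplus V\oplus\g^*$ has a Lie bracket which leaves \eqref{product} invariant and satisfies $[\xi,a]=\xi\cdot a$ for $\xi\in\g$. Moreover, there is a homomorphism $\rho:\fd\to\Gamma(TP)$ with the following properties.
\begin{enumerate}
\item Each $\rho_p:\fd\to T_pP$ is surjective. Its kernel $\fl_p$ is an isotropic subalgebra of dimension $k$ which pairs nondegenerately with $\g$. The horizontal space at $p$ is $\rho_p(\fl_p^\perp)$.
\item Near the image of $p$, the space $(M,g,H)$ is isomorphic to $M(\fd,\g,\fl_p)$.
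\item If $g$ is complete and $G$ is compact, then the regular set of $(\fd,\g,\fl_p)$ is all of $\sD$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct a frame with $\Gamma=0$ in two steps.

First define $A^*:\g^*\to V$ by $(A^*\alpha,v)=\alpha(A_v)$, and put
\[
s_\xi=e_\xi,\qquad s_v=e_v+e_{A_v},\qquad s_\alpha=e_\alpha-e_{A^*\alpha}-\tfrac12e_{A(A^*\alpha)} .
\]
This is a frame. By the Leibniz rule, \eqref{equiv}, Lemma~\ref{bianchi} and \eqref{nablaA},
\[
[\bar e_x,s_v]_+=e_{(\nabla_xA)_v-R(x,v)}=0 .
\]
Thus $\Gamma_x(a,b)$ vanishes whenever $a$ or $b$ lies in $\g\oplus V$. Hence $[\bar e_x,s_\alpha]_+=e_{\Lambda_x\alpha}$ for a function $\Lambda_x$ with values in the skew-symmetric maps $\g^*\to\g$.

Next apply \eqref{jacobi} to $(\alpha,v,w)$. The three derivative terms vanish. The brackets $[s_v,s_w]$, $[s_w,s_\alpha]$ and $[s_\alpha,s_v]$ lie in $F_+$, while $[\bar e_x,s_v]$ and $[\bar e_x,s_w]$ lie in $F_-$. One term survives:
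\[
B_x\,C(\alpha,v,w)=\big((\Lambda_x\alpha)v,w\big).
\]
Regard $C(\alpha,v,w)$ as an equivariant function with values in $\mathrm{Hom}(\g^*,\so(V))$. Let $\Pi$ be its orthogonal projection to the subspace $\Lambda^2\g$ of skew-symmetric maps $\g^*\to\g$. Then $B_x\Pi=\Lambda_x$. Replacing $s_\alpha$ by $s_\alpha-e_{\Pi\alpha}$ gives a frame with $\Gamma=0$.

In this frame, \eqref{jacobi} gives $B_xC=0$. So $C$ is constant along horizontal curves, hence constant on $P$. All brackets $[s_a,s_b]$ lie in $F_+$. The formula $[s_a,s_b]=s_{[a,b]}$ therefore defines a Lie bracket on $\fd$ with the stated properties, and $\rho(a)=\pi(s_a)$ is a homomorphism.

At $p$, the anchor maps $F_+$ onto $T_pP$ with kernel spanned by the $e_\alpha$. This kernel is isotropic and dual to the span of the $e_\xi$. Under $s$ it corresponds to $\fl_p$, which is a subalgebra because it is a stabiliser. The space $(\g\oplus\fl_p)^\perp$ corresponds to the span of the $e_v$, which the anchor maps onto the horizontal space. This proves part 1.

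The homomorphism $\rho$ integrates to a local right action of $\sD$ on $P$. The orbit map $\gamma\mapsto p\gamma$ has differential $\rho\circ\phi$, and $\fl_{p\gamma}=\Ad_{\gamma^{-1}}\fl_p$. We have $\rho(\xi)=\xi^\#$ and $\theta(\rho(\xi+v))=v$. By the previous paragraph, the orbit map pulls $\theta$ and $\omega$ back to the forms \eqref{modelforms}. These determine the metric and the torsion, which proves part 2.

For part 3, observe that
\begin{equation}\label{generate}
\fd=\g+V+[V,V].
\end{equation}
Indeed, a vector orthogonal to the right-hand side is an element $\xi\in\g$ with $(\xi v,w)=0$ for all $v,w$. The integral curves of $\rho(\xi+v)$ project to curves of constant speed $|v|$ in $M$. Since $M$ is complete and $P\to M$ is proper, these vector fields are complete.

By Palais' theorem \cite{Palais}, a finite-dimensional Lie algebra of vector fields generated by complete fields integrates to a global action of the simply connected group. So $\Ad_{\gamma^{-1}}\fl_p=\fl_{p\gamma}$ for every $\gamma\in\sD$. By part 1, every $\gamma$ is regular.
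\end{proof}

For $\g=0$ this is the Cartan--Schouten theorem for closed torsion.

\section{Local classification for irreducible holonomy}\label{local}

\begin{proposition}\label{algebras}
In Theorem~\ref{structure}, suppose that $V$ is irreducible. Then $(\fd,\g,\fl_p)$ has one of the following forms.
\begin{enumerate}
\item $\fd$ is the double extension \eqref{double}, and $\fl_p$ is conjugate to $\g$ under $\sD$.
\item $\fd=\fk\oplus\bar\g$, with $\fk$, $\g$ and $\fl_p$ as in Theorem~\ref{B}(d).
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\g\pr=0$, the module $V$ is not the isotropy module of a symmetric space. In particular $n\ge3$, and $V$ is not the adjoint module. Being faithful and irreducible, $V$ is then not isomorphic to a submodule of $\g\oplus\g^*$. So every ideal of $\fd$ either contains $V$ or is orthogonal to $V$.

Let $\fj$ be the ideal generated by $V$, and put $\ii=\fj^\perp$. Then $\ii$ is the largest ideal orthogonal to $V$, and $[\ii,\fj]=0$. Hence $\ii\cap\g=0$. By \eqref{generate}, $\fd=\g+\fj$. Every non-zero ideal of $\fd/\ii$ contains the image $\fk$ of $\fj$. Thus $\fk$ is the unique minimal ideal of $\fd/\ii$, and it is abelian or simple.

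\emph{Suppose that $\fk$ is abelian.} Then $V$ is an ideal of $\fd/\ii=\g+\fk$, so $\fk=V$ and $\dim\ii=k$. Comparing dimensions gives $\fj=V\oplus\ii$. Therefore $\ii$ is isotropic, it is dual to $\g$, and $[V,V]\subset\ii$. Invariance of the scalar product now gives the brackets \eqref{double}, with $\ii$ in the role of $\g^*$.

Write $\fl=\fl_p$. The scalar product on $\fj$ is semidefinite with kernel $\ii$, so $\fl\cap\fj=\fl\cap\ii$. The space $(\fl+\fj)^\perp$ contains $\fl\cap\ii$ and has dimension $\dim(\fl\cap\fj)$. Hence it equals $\fl\cap\ii$, and
\[
\fl^\perp\subset\fl+\fj .
\]
It follows that the distribution $\rho(\fj)$ contains the horizontal distribution. It is involutive. It has constant rank, because $\fj$ is an ideal and nearby stabilisers are conjugate. As horizontal curves connect all points of $P$, it has only one leaf. Thus $\fl+\fj=\fd$, and $\fl\cong\fd/\fj\cong\g$.

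Both $[\fl,\fl]$ and $\g'$ are Levi subalgebras of $\fd$. By Malcev's theorem we may conjugate $\fl$ so that they agree. If $\mathfrak z\neq0$, the centre of $\fl$ is spanned by a $\g'$-invariant vector $z+v+\mu$ with $0\ne z\in\mathfrak z$. Invariance gives $v=0$ and $\mu|_{\g'}=0$, and isotropy gives $\mu(z)=0$. So $\fl=\g$.

\emph{Suppose that $\fk$ is simple.} A simple ideal is a direct summand, so $\fd/\ii=\fk$. Hence $\fd=\fj\oplus\ii$, and we identify $\fj$ with $\fk$. The projection $\g\to\fk$ is injective and the projection $\g\to\ii$ is surjective. Since $G$ is compact, the image of $\g$ in $\fk$ lies in a maximal compact subalgebra $\mathfrak c$.

If $\fk$ were complex, then $\fk=\mathfrak c\oplus i\mathfrak c$ would contain $V$ with even multiplicity. So $\fk$ is absolutely simple, and its scalar product is a multiple of the Killing form. This is definite on $\mathfrak c$. The kernel of $\g\to\ii$ is an isotropic subspace of $\mathfrak c$, so it vanishes.

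Therefore $\ii\cong\bar\g$, the subalgebra $\g$ is diagonal, and $\fk/\g\cong V$. The pair $(\fk,\g)$ is not symmetric, so $\mathfrak c\ne\g$. Irreducibility gives $\mathfrak c=\fk$. The scalar product of $\fk$ is positive on $V$, hence positive definite. Finally $\fl_p\cap\fk=0$, so $\fl_p$ is the graph of a homomorphism $\iota:\g\to\fk$. It is isometric because $\fl_p$ is isotropic.
\end{proof}

\begin{proposition}\label{finitetype}
Suppose that the Bismut holonomy is the holonomy group of an irreducible symmetric space and is not in \eqref{list}. Then the conclusion of Theorem~\ref{B}(b) holds.
\end{proposition}

\begin{proof}
Put $\mathcal P_j=(S^jV^*\otimes\g)\cap\big((V^*)^{\otimes(j-1)}\otimes\g\pr\big)$. By the standard criterion for finite type \cite{BCG}, $\mathcal P_j=0$ for large $j$ if the complexification of $\g\pr$ contains no map of rank one.

By Theorem~\ref{LG}(2), such a map would be $u\mapsto[u,v]$ with $0\neq v\in V^{\mathbb C}$. Up to a factor its transpose is $\xi\mapsto\xi v$. The annihilator of $v$ in $(\g')^{\mathbb C}$ would then have codimension at most one, and so would contain a Borel subalgebra. This forces $v$ to be $\g'$-invariant, which is impossible. Fix $j$ with $\mathcal P_j=0$.

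Since $dH=0$, the curvature $R^-$ of $\nabla^-$ satisfies $(R^-(u,v)x,y)=(R(x,y)u,v)$; see \cite{GFS}. The difference $\nabla-\nabla^-$ is given by $H$. So the second Bianchi identity of $\nabla^-$ expresses $\partial\big(u\mapsto(\nabla_uR)(x,y)\big)$ as a bilinear function of $H$ and $R$.

Differentiate this relation $j-1$ times, using Lemma~\ref{bianchi} for $\nabla H$. Use the Ricci identity for the parts of $\nabla^jR$ that are not symmetric in the differentiation slots. Since $\mathcal P_j=0$, these relations express $\nabla^jR$ as a universal polynomial in
\[
\mathcal F=(H,R,\nabla R,\dots,\nabla^{j-1}R).
\]
Thus both the structure functions of the coframe $(\theta,\omega)$ and the coframe derivatives of $\mathcal F$ are universal polynomials in $\mathcal F$. In exponential coordinates on $P$, the triple $(\mathcal F,\theta,\omega)$ therefore solves a polynomial system of ordinary differential equations along rays. It is real analytic and determined by the value of $\mathcal F$ at the origin.
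\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If $\g\pr\ne0$, Propositions~\ref{dichotomy} and~\ref{finitetype} give (a) or (b). If $\g\pr=0$, Theorem~\ref{structure} and Proposition~\ref{algebras} give (c) or (d).
\end{proof}

\section{Holonomy of complete manifolds}\label{complete}

To exclude case (d), we use the following consequences of classical classifications. Let $(\fk,\g)$ be a non-symmetric isotropy irreducible pair with $\fk$ compact and simple.
\begin{enumerate}
\item[(F1)] By Wolf's list \cite{Wolf,Besse}, $\g$ is semisimple. In $\mathfrak e_8$ it is $\su(9)$, $\su(3)\oplus\mathfrak e_6$ or $\g_2\oplus\mathfrak f_4$. In $\mathfrak e_7$ it is $\su(3)\oplus\su(6)$, $\g_2\oplus\fsp(3)$, $\su(2)\oplus\mathfrak f_4$ or $\su(3)$. The last has Dynkin index $21$, and each of the other six has a simple ideal of index $1$. In $\so(N)$, the algebra $\g$ is simple or equal to $\fsp(1)\oplus\fsp(N/4)$.
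\item[(F2)] Let $\fk=\so(N)$, $\su(N)$ or $\fsp(N)$, and exclude $(\so(7),\g_2)$. Then $\hat\g=\g$, $\g\oplus\fu(1)$ or $\g\oplus\fsp(1)$, acting on $W=\mathbb R^N$, $\mathbb C^N$ or $\mathbb H^N$ respectively, is the isotropy algebra of an irreducible symmetric space \cite{WZ}.
\item[(F3)] Consider the irreducible compact symmetric pairs in one of three classes: those with simple isotropy algebra, the Hermitian ones, or the quaternionic ones. Within each class, a pair is determined by its isotropy algebra and its dimension. In the quaternionic class the isomorphism can be chosen to match the distinguished ideals $\fsp(1)$. This is read off from the lists of Cartan and Wolf \cite{Besse}.
\item[(F4)] Two homomorphisms $\su(2)\to\fk$ of the same index $j$ are conjugate by an inner automorphism in each of the following cases \cite{Dynkin}: $j=1$; $\fk$ is $\g_2$, $\mathfrak f_4$ or $\mathfrak e_6$; $\fk=\mathfrak e_7$ and $j=21$.
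\end{enumerate}

\begin{lemma}\label{conjugate}
For every isometric homomorphism $\iota:\g\to\fk$ there is $0\neq\xi\in\g$ such that $\iota(\xi)$ and $\xi$ are conjugate by an inner automorphism of $\fk$.
\end{lemma}

\begin{proof}
An isometric homomorphism preserves the index of every subalgebra $\su(2)\subset\g$. So (F1) and (F4) settle all exceptional $\fk$. They also settle $\g_2\subset\so(7)$ and $\fsp(1)\oplus\fsp(m)\subset\so(4m)$, which contain an $\su(2)$ of index $1$.

In the remaining cases (F2) applies, and $\g$ is simple if $\fk=\so(N)$. Let $t$ be the given representation of $\hat\g$ on the real vector space $W$. Let $t'$ be the representation obtained by letting $\g$ act through $\iota$ instead. The two have the same trace form.

Let $b$ be the invariant scalar product on $\hat\g$ coming from the compact symmetric pair in (F2). For an orthogonal representation of $\hat\g$ on $W$, let $(t_a)$ be the images of a $b$-orthonormal basis, and put
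\[
\Omega_{ijkl}=\sum_a\sum_{\mathrm{cycl}(i,j,k)}(t_a)_{ij}(t_a)_{kl},\qquad Q=\sum_at_a^2 .
\]
The bracket $\Lambda^2W\to\hat\g$ that is $b$-dual to the action satisfies the Jacobi identity exactly when $\Omega=0$. This is the criterion of Cartan and Kostant \cite{Kostant}. Expanding the square gives
\[
\sum_{i,j,k,l}\Omega_{ijkl}^2=3\sum_{a,b}(\tr t_at_b)^2-3\sum_{a,b}\tr\big([t_a,t_b]^2\big)-6\tr Q^2 .
\]
The first two sums on the right, and $\tr Q$, depend only on the trace form. For $t$ we have $\Omega=0$, and $Q$ is scalar. The Cauchy--Schwarz inequality gives $\tr Q'^2\ge\tr Q^2$ for $t'$. Hence $\Omega'=0$, and $Q'$ is a non-zero scalar.

So $t'$ is the isotropy representation of a compact symmetric pair without flat factor. A product decomposition of this pair would split $\hat\g$ into ideals acting on separate summands of $W$. But either $\hat\g$ is simple, or its centre $\fu(1)$ or its ideal $\fsp(1)$ acts on $W$ without fixed vectors. So the pair is irreducible.

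By (F3), $\iota(\g)=\varphi\g\varphi^{-1}$ for an orthogonal map $\varphi$ of $W$ that normalises the additional $\fu(1)$ or $\fsp(1)$. In the quaternionic case we may take $\varphi\in\Sp(N)$. In the complex case we may take $\varphi\in\U(N)$, because the complex conjugate of a representation of $\g$ is equivalent to its twist by a Chevalley involution.

Thus $\iota=\Ad_\varphi\circ\sigma$ for an automorphism $\sigma$ of $\g$. As $\g$ is semisimple, the fixed algebra $\g^\sigma$ is non-zero. In the complex and quaternionic cases any non-zero $\xi\in\g^\sigma$ will do.

In the real case $\varphi\in\mathrm O(N)$. It suffices to find a non-zero $\xi\in\g^\sigma$ with non-trivial kernel on $\mathbb R^N$, since such a $\xi$ commutes with a reflection. If $\g^\sigma$ has rank at least two, take $\xi$ in the kernel of a weight. Otherwise $\g$ is $\su(2)$ or $\su(3)$. Their symmetric isotropy representations have dimensions $3$, $5$ and $8$, and each has a zero weight.
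\end{proof}

The next example uses the torus deformation of Lunin and Maldacena \cite{LM}.

\begin{proposition}\label{example}
For each $m\ge2$ there is a complete $(g,H)$ on $T^*\mathbb{CP}^m$ with Bismut holonomy $\Sp(m)\U(1)$.
\end{proposition}

\begin{proof}
Calabi's metric $g_0$ is complete and has holonomy $\Sp(m)$ \cite{Calabi}. Let $Y_1$ generate the rotation of the fibres. It is a Killing field which preserves the complex structure $I$ and rotates $J$ and $K$. Let $Y_2$ generate a circle in the triholomorphic group $\SU(m+1)$. The torus generated by $Y_1,Y_2$ preserves the $\Sp(m)\U(1)$-structure determined by $I$ and the plane spanned by $J,K$.

On $\mathbb TM$ with the untwisted bracket consider the orthogonal map
\[
\Phi(X+\alpha)=X+\beta\alpha+\alpha,\qquad \beta\alpha=t\big(\alpha(Y_1)Y_2-\alpha(Y_2)Y_1\big).
\]
It carries the generalised metric of $g_0$ to a new one, with data $(g_t,H_t)$. For one-forms, $|\alpha|^2_{g_t}=|\alpha|^2_{g_0}+|\beta\alpha|^2_{g_0}$. There is a smooth proper torus-invariant function $r$ with $|dr|_{g_0}$ bounded. Since $\beta\,dr=0$, the metric $g_t$ is complete.

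On the dense open set where $Y_1,Y_2$ are independent, take coordinates $(x^i,y^1,y^2)$ with $Y_a=\partial/\partial y^a$. The bracket of sections independent of $y$ is
\[
[s,s']=\sum_i\big(s^i\partial_is'-s'^i\partial_is+2\la\partial_is,s'\ra\,dx^i\big),\qquad s^i=dx^i(\pi s).
\]
The map $\Phi$ has constant coefficients, fixes the $dx^i$ and does not change the $s^i$. So it preserves this bracket.

Choose a local invariant frame of the $\Sp(m)\U(1)$-structure, and transport it by $\Phi$ to the new bundle $E_+$. By \eqref{hitchin}, the connection forms of $\nabla^+$ in these frames are related by
\[
\omega_t=\omega_0\circ(1-\beta g_0)^{-1}.
\]
So $\nabla^+$ preserves the transported structure on a dense set, hence everywhere. Its holonomy algebra $\g_t$ lies in $\fsp(m)\oplus\fu(1)$. Finitely many parallel translates of curvature operators span $\g_0=\fsp(m)$. For small $t$, the algebra $\g_t$ therefore projects onto $\fsp(m)$. Taking commutators shows that it contains $\fsp(m)$.

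Let $\vartheta_t$ be the $\fu(1)$-component of $\omega_t$. Then $d\vartheta_0=0$. In an invariant frame $\omega_0(Y_a)=\nabla^{g_0}Y_a$, so $\vartheta_0(Y_2)=0$ and $\vartheta_0(Y_1)=c$ is a non-zero constant. Thus
\[
d\vartheta_t=-tc\,d(g_0Y_2)+O(t^2).
\]
The Killing field $Y_2$ is not parallel, so this is non-zero for small $t\neq0$. Hence $\g_t=\fsp(m)\oplus\fu(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
Every irreducible Riemannian holonomy group occurs on a compact manifold with $H=0$ \cite{Besse,Joyce}. Proposition~\ref{example} provides $\Sp(m)\U(1)$.

Suppose that another irreducible group occurs on a complete manifold, which we may take to be simply connected. By Proposition~\ref{dichotomy}, $\g\pr=0$. By Theorem~\ref{structure}(3), every conjugate of $\fl_p$ pairs nondegenerately with $\g$. Since $\g$ is isotropic, every conjugate of $\fl_p$ meets $\g$ trivially.

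This fails in both cases of Proposition~\ref{algebras}. In the first, $\fl_p$ is conjugate to $\g$. In the second, Lemma~\ref{conjugate} gives a non-zero $(\iota\xi,\xi)\in\fl_p$ which is conjugate to $(\xi,\xi)\in\g$.
\end{proof}

\section{Holonomy of compact manifolds}\label{compact}

The decomposition \eqref{decomp} is invariant under the normaliser of $\g$ in $\mathrm O(V)$. So $A$ and the one-form $\zeta=\tr A$ are defined on $M$ itself, and not only on its universal cover. The Ricci tensor of $\nabla$ is
\[
\mathrm{Rc}^+(x,y)=\sum_i(R(u_i,x)y,u_i)=\big(\mathrm{Rc}-\tfrac14H^2-\tfrac12d^*H\big)(x,y).
\]
Taking the trace in \eqref{nablaA} gives the following.

\begin{corollary}\label{soliton}
If all elements of $\g\pr$ are trace-free, then $\mathrm{Rc}^++\nabla\zeta=0$.
\end{corollary}

This is the equation of a steady generalised Ricci soliton. On a compact manifold it implies that $\mathrm{Rc}^++\nabla df=0$ for some function $f$. This is the extension of Perelman's theorem to non-zero $H$; see \cite{OSW}, \cite[Corollary~6.11]{GFS} and \cite[\S2.4]{PW}. We combine it with a calibration identity of the kind used in \cite{GMW} for supersymmetric backgrounds.

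\begin{proof}[Proof of Theorem~\ref{A}(1)]
In view of Section~\ref{complete}, it remains to exclude $\g=\fsp(m)\oplus\mathbb RI$, $m\ge2$, on compact manifolds.

Let $\Psi_I$ be the four-form with components $\sum_{\mathrm{cycl}(i,j,k)}I_{ij}I_{kl}$, and define $\Psi_J$ and $\Psi_K$ likewise. A four-form $\Psi$ acts on $\so(V)$ by $\Psi(\xi)_{kl}=\frac12\xi_{ij}\Psi_{ijkl}$, with summation over repeated indices. Then
\[
\Psi_I(\xi)=\tfrac12\xi_{ij}I_{ij}\,I+I\xi I .
\]
So each of the three forms acts as $-1$ on $\fsp(m)$. On $I$ they act as $2m-1$, $1$ and $1$ respectively. Therefore
\[
\Psi=\frac1{m-1}\Psi_I-\frac m{2(m-1)}(\Psi_J+\Psi_K)
\]
acts as the identity on $\g$. It is invariant under the normaliser of $\g$, so it defines a $\nabla$-parallel four-form on $M$.

Let $S\in V^*\otimes\g$, and write $S_{ijk}=(S_{u_i}u_j,u_k)$. Below, cyclic sums are over $j,k,l$. The $\g$-invariance of $\Psi$ gives $\cyc S_{ijp}\Psi_{ipkl}=(\tr S)_p\Psi_{pjkl}$. We also have
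\[
\tfrac12(\partial S)_{jip}\Psi_{ipkl}=S_{jkl}-S_{ijp}\Psi_{ipkl}.
\]
Together these give
\begin{equation}\label{calibration}
\tfrac12\cyc(\partial S)_{jip}\Psi_{ipkl}=(\partial S)_{jkl}-(\tr S)_p\Psi_{pjkl}.
\end{equation}
By irreducibility, no non-zero vector contracts trivially with $\Psi$. So $\partial S=0$ implies $\tr S=0$, and Corollary~\ref{soliton} applies. The one-form $\zeta-df$ is then $\nabla$-parallel, and it vanishes by irreducibility.

The parallel three-form $H_0$ vanishes because $-1\in G$. Thus $H=\partial A$. Since $\nabla\Psi=0$, the left-hand side of \eqref{calibration} for $S=A$ equals $-\nabla^g_i\Psi_{ijkl}=(d^*\Psi)_{jkl}$. With $\zeta=df$, the identity becomes
\[
d^*(e^{-f}\Psi)=e^{-f}H .
\]
Pair it with $H$ and integrate over $M$. As $dH=0$, we obtain $H=0$. Then $\nabla$ is the Levi-Civita connection, which cannot have holonomy $\Sp(m)\U(1)$.
\end{proof}

\section{Comparison with the physics literature}\label{physics}

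\paragraph{The model spaces.}
The spaces $M(\fd,\g,\fl)$ are the targets of Wess--Zumino--Witten models gauged by a pair of null subgroups. They are special cases of the dressing cosets of Klim\v c\'ik and \v Severa \cite{KS}; see \cite{SV} for a treatment by Courant algebroids. Case (c) of Theorem~\ref{B} is the non-abelian T-dual of Euclidean space with respect to $G$ \cite{OQ,Sfetsos}. Case (d) is the coset model of the pair $(\fk,\g)$, gauged asymmetrically \cite{QS} if $\iota$ is not the inclusion. The reduction of the holonomy in these models reflects the familiar coupling of the fermions to the gauge field.

Tensors parallel for $\nabla^\pm$ give rise to chiral currents of the sigma model \cite{HP}. Theorem~\ref{B} says that an irreducible holonomy group outside the list of Theorem~\ref{A}(2) forces the target to be locally one of these two kinds of coset.

\paragraph{The generalised Einstein equations.}
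For $\mathrm{div}=\mathrm{div}^{\mathcal G}-2\la g^{-1}\zeta+\zeta,\cdot\ra$, the formula of \cite{CMMS} for the generalised Ricci tensor on $E_-\times E_+$ reduces to $\mathrm{Rc}^++\nabla\zeta$. By Proposition~\ref{dichotomy} and Corollary~\ref{soliton}, together with \eqref{calibration} for $\Sp(m)\U(1)$, this vanishes whenever the Bismut holonomy is irreducible and not a Riemannian holonomy group. Every such generalised metric is therefore generalised Ricci-flat for a divergence operator determined by its holonomy structure.

\end{document}
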